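\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{geometry}
\usepackage[colorlinks,allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}
\newtheorem*{corA}{Corollary 1}
\newtheorem*{corB}{Corollary 2}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{nota}{Notations}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\adeg}{adeg}

\title{An Expansion Theorem for Primitive Triangulations and an Application to the Algebraic Degree of Patchworked Surfaces}
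\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We first construct, in every dimension $n\geq 3$, primitive triangulations of a dilated simplex that cannot be cut in halves without removing a positive proportion of their vertices. We then deduce that Viro's theorem fails without its convexity hypothesis already for surfaces of $\RP^3$, and that it fails by a power of the degree: some primitive T-surfaces of degree $d$ are not isotopic to any real algebraic surface of degree less than $c\,d^{3/2}$. The obstruction lies in the link formed by their toric components. For such links the exponent is optimal: each of them is realised by an algebraic surface of degree at most $C\,d^{3/2}$.
\end{abstract}

\section{Introduction}

This article measures the price of dropping convexity from combinatorial patchworking. Let $\Delta_d$ be the standard $n$-simplex dilated by $d$. From a triangulation $K$ of $\Delta_d$ with integral vertices, and a sign on each vertex, patchworking builds a piecewise linear hypersurface of $\RP^n$ called a \emph{T-hypersurface of degree $d$}. O.~Viro proved that, when $K$ is convex\footnote{Its maximal simplices are the domains of linearity of a convex piecewise affine function.}, this hypersurface is isotopic to a non-singular real algebraic hypersurface of degree $d$, see~\cite{Vir}. His theorem is the main source of examples for Hilbert's sixteenth problem, which asks for the possible arrangements of real algebraic curves in the plane and of real algebraic surfaces in space.

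The construction makes sense for every triangulation, and much of the algebraic theory is known to survive the loss of convexity. I.~Itenberg and E.~Shustin~\cite{IS03} showed that all T-hypersurfaces obey the Smith--Thom inequality and the classical congruences. The same happens with the tropical homology of I.~Itenberg, L.~Katzarkov, G.~Mikhalkin and I.~Zharkov~\cite{IKMZ}. The Lefschetz theorem of C.~Arnal, A.~Renaudineau and K.~Shaw~\cite{ARS}, and the bounds on Betti numbers of A.~Renaudineau and K.~Shaw~\cite{RS}, were extended to non-convex primitive\footnote{The vertices of each maximal simplex form an affine basis of the lattice.} triangulations by E.~Brugallé, L.~López de Medrano and J.~Rau~\cite{BLR}. J.~Chenal~\cite{Che} then obtained a Lefschetz theorem for arbitrary integral subdivisions of simple polytopes. Behind these results stand two questions raised in~\cite{IS03}: \emph{Is every patchworked hypersurface isotopic to an algebraic hypersurface of the same degree? If not, how far from algebraic can it be?}

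The earlier work on the first question mostly deals with curves. J.~De Loera and F.~Wicklin~\cite{DW} studied non-convex T-curves of small degree, and I.~Itenberg and E.~Shustin~\cite{IS02} realised T-curves by pseudoholomorphic curves. B.~Bertrand and E.~Brugallé showed that convexity is superfluous for trigonal curves~\cite{BB06}. With a more general kind of patchworking, they also found curves in ruled surfaces whose position with respect to the ruling is not algebraic~\cite{BB08}. For isotopy types of T-hypersurfaces, the necessity of convexity is still recorded as unknown in~\cite{AS}. (The opposite comparison is better understood: some algebraic curves are not T-curves of the same degree, see~\cite{Gei}.)

Our starting point is combinatorial. The standard triangulation of $\Delta_M$ has about $M^n$ vertices, and one cuts it in halves by removing the $O(M^{n-1})$ vertices of a coordinate hyperplane. Let $\sep(K)$ denote the number of vertices that have to be removed to halve a triangulation\footnote{See Definition~\ref{def:sep}.} $K$. From dimension $3$ on, it can be a positive proportion of all the vertices.

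\begin{thmA}[Expansion Theorem]
Let $n\geq 3$ be an integer and $m\geq 2$ be an even integer. There is a primitive triangulation $K$ of the $n$-simplex $\Delta_{24n^2m}$ such that $\sep(K)\geq m^n/(40n)$.
\end{thmA}

An algebraic hypersurface, by contrast, is easy to cut, since its hyperplane sections have few components. To confront the two facts, we record the incidences between the edges and the triangles of $K$ in the linking numbers of the components of a T-hypersurface.

\begin{thmB}
For every $n\geq 3$ there is a constant $c>0$ with the following property. In every large enough degree $d$, there is a primitive T-hypersurface $X\subset\RP^n$ of degree $d$ that no homeomorphism of $\RP^n$ maps onto a union of connected components of a real algebraic hypersurface of degree less than:
\[
c\,d^{\,n/(n-1)}.
\]
\end{thmB}

\begin{corA}
Viro's theorem is false without the convexity hypothesis in every dimension $n\geq 3$ and in every large enough degree, even for primitive triangulations. It remains false if one allows the degree of the algebraic hypersurface to be multiplied by a constant.
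\end{corA}

This answers Questions~2 and~3 of~\cite{IS03} negatively for all $n\geq 3$. The main case is that of surfaces, where the exponent is $3/2$ and the components that we use are tori. Let us say that a surface of $\RP^3$ \emph{carries} a link $L$ if some of its components bound disjoint solid tori whose cores form a link isotopic to $L$. Our last theorem is a construction of algebraic surfaces that matches the obstruction.

\begin{thmC}
Let $L$ be a polygonal link of $\RP^3$ with $N$ edges. There is a non-singular real algebraic surface of degree at most $15\sqrt{N}$ whose real locus is isotopic to the boundary of a tubular neighbourhood of $L$.
\end{thmC}

\begin{corB}
Let $D(d)$ be the least integer such that every link carried by a T-surface of degree $d$ is carried by a non-singular real algebraic surface of degree at most $D(d)$. There are constants $c,C>0$ such that, for all large enough $d$:
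\[
c\,d^{3/2}\leq D(d)\leq C\,d^{3/2}.
\]
The same holds if one only considers primitive T-surfaces.
\end{corB}

For convex triangulations the corresponding number is at most $d$. Hence, as far as links are concerned, the price of non-convexity is exactly a factor of order $\sqrt{d}$ in the degree.

Several ideas are borrowed. Slicing by planes to show that an expander needs much room goes back to A.~Kolmogorov and Y.~Barzdin~\cite{KB}, and was developed by M.~Gromov and L.~Guth~\cite{GrGu}. V.~Dujmović, A.~Sidiropoulos and D.~Wood~\cite{DSW} showed that some expanders have straight-line drawings in three-dimensional grids of linear volume. Here we need the drawing to fit in a simplex and to be part of a primitive triangulation. The expanders that we use are those of G.~Margulis~\cite{Mar} and of O.~Gabber and Z.~Galil~\cite{GaGa}. Our elementary blocks are a variation on the staircase triangulations of prisms, see~\cite{DRS}.

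\section{Triangulations and T-Hypersurfaces}

In this section we fix our conventions and collect the operations on triangulations that will be needed.

\subsection{T-Hypersurfaces}

\begin{nota}
We set $\Delta_d:=\{x\in\R_{\geq0}^{n+1}\mid x_0+\dots+x_n=d\}$. The vectors of the canonical basis are denoted by $e_i$ and their sum by $\one$. An integral simplex is \emph{primitive} if its vertices form an affine basis of the lattice points of its affine span. A triangulation is \emph{primitive} if all its simplices are. A simplex of a triangulation of $\Delta_d$ is \emph{interior} if it is not contained in $\partial\Delta_d$.
\end{nota}

\begin{defi}[T-Hypersurface]
Let $K$ be a triangulation of $\Delta_d$ with integral vertices and $\varepsilon$ be a function from its vertices to $\{\pm1\}$. The images of $K$ under the group $\{\pm1\}^{n+1}$ triangulate the sphere $\{|x_0|+\dots+|x_n|=d\}$. We extend $\varepsilon$ to the vertices of this sphere by the rule:
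\[
\varepsilon(s_0v_0,\dots,s_nv_n):=s_0^{v_0}\cdots s_n^{v_n}\,\varepsilon(v),
\]
and then affinely on every simplex. The zero set of this extension is invariant under the antipodal map. Its image in $\RP^n$ is the \emph{T-hypersurface} of $(K,\varepsilon)$. We say that it has \emph{degree} $d$, and that it is \emph{primitive} if $K$ is.
\end{defi}

We identify $\Delta_d$ with its image in $\RP^n$. Note that a segment in any of the symmetric copies of $\Delta_d$ is mapped to a segment of a projective line.

\begin{defi}[Algebraic Degree]
The \emph{algebraic degree} $\adeg X$ of a closed subset $X$ of $\RP^n$ is the infimum of the integers $D\geq1$ for which a homeomorphism of $\RP^n$ maps $X$ onto a union of connected components of the real zero set of a form of degree $D$. The form is allowed to be singular.
\end{defi}

If $X'$ is a union of components of $X$ then $\adeg X'\leq\adeg X$. By Viro's theorem, a T-hypersurface of degree $d$ built on a convex triangulation has algebraic degree at most $d$.

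A sub-complex $L$ of a triangulation is \emph{full} if it contains every simplex whose vertices all belong to $L$. In that case $L$ meets each simplex along a face, which is convex. Hence $L$ remains full in every subdivision.

\begin{lemm}\label{lem:signs}
Let $K$ be a triangulation of $\Delta_d$ with integral vertices and $L$ be a full sub-complex disjoint from $\partial\Delta_d$. There is a regular neighbourhood of $L$, contained in the interior of $\Delta_d$, whose boundary is a union of components of a T-hypersurface built on $K$.
\end{lemm}

\begin{proof}
Let $\varepsilon$ be $-1$ on the vertices of $L$ and $+1$ on the other vertices. Since $L$ is full, $U:=\Delta_d\cap\{\varepsilon\leq0\}$ is a derived, hence regular, neighbourhood of $L$, see~\cite[Chapter~3]{RoSa}. As $\varepsilon$ equals $1$ on $\partial\Delta_d$, the set $U$ avoids $\partial\Delta_d$. Its boundary $\Delta_d\cap\{\varepsilon=0\}$ is therefore open and closed in the T-hypersurface.
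\end{proof}

\subsection{Primitive Triangulations}

\begin{defi}[Standard Triangulation]
The hyperplanes $x_i\in\Z$ and $x_i-x_j\in\Z$ cut $\R^k$ into the primitive simplices:
\[
[v,\;v+e_{\pi(1)},\;v+e_{\pi(1)}+e_{\pi(2)},\;\dots,\;v+\one],
\]
where $v\in\Z^k$ and $\pi$ is a permutation. They form the \emph{standard triangulation} of $\R^k$.
\end{defi}

It is invariant under integral translations and permutations of the coordinates. Every box with integral vertices is a sub-complex. So is the simplex $\{M\geq x_1\geq\dots\geq x_n\geq0\}$ of $\R^n$, which is isomorphic to $\Delta_M$ as an integral polytope.

\begin{defi}[Shuffle]
Let $\sigma$ be a primitive simplex and $\ell\geq1$ be an integer. A \emph{step} is a pair $(v,j)$ where $v$ is a vertex of $\sigma$ and $j\in\{1,\dots,\ell\}$. A \emph{shuffle} is a total order on the steps in which $(v,j)$ always precedes $(v,j+1)$.
\end{defi}

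Given a shuffle, let $h_i$ be the affine function on $\sigma$ whose value at a vertex $v$ is the number of steps of the form $(v,j)$ among the first $i$ steps. These functions increase from $0$ to $\ell$. We associate to the $i^{\rm th}$ step the region of $\sigma\times[0,\ell]$ that lies between the graphs of $h_{i-1}$ and $h_i$.

\begin{lemm}\label{lem:shuffle}
These regions are the maximal simplices of a primitive triangulation of $\sigma\times[0,\ell]$. The graph of every $h_i$ is one of its simplices. For every face $\tau$ of $\sigma$, the triangulation induced on $\tau\times[0,\ell]$ is that of the restricted shuffle.
\end{lemm}

\begin{proof}
The functions $h_{i-1}$ and $h_i$ differ at only one vertex, and by $1$. Thus the $i^{\rm th}$ region is a simplex with a vertical edge of length $1$ and with projection $\sigma$. It is therefore primitive. The regions cover the prism. For $i<i'$, the intersection of the $i^{\rm th}$ and $i'^{\,\rm th}$ regions is the graph of $h_i$ above the face of $\sigma$ on which $h_i=h_{i'-1}$. This is a face of both. The last claim follows by restricting the functions $h_i$ to $\tau$.
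\end{proof}

Suppose that $\sigma$ belongs to the standard triangulation of $\R^{n-1}$. Its \emph{standard shuffle} orders the steps $(v,j)$ by increasing $j$, and breaks ties by decreasing sum of the coordinates of $v$. It produces the standard triangulation of $\sigma\times[0,\ell]\subset\R^n$.

The following way of raising the degree is classical, compare with~\cite{IV}.

\begin{lemm}\label{lem:extend}
Every primitive triangulation of $e_0+\Delta_d$ extends to a primitive triangulation of $\Delta_{d+1}$.
\end{lemm}

\begin{proof}
It remains to triangulate the slab $\Delta_{d+1}\cap\{x_0\leq1\}$, whose vertices are $a_i:=e_0+de_i$ and $b_i:=(d+1)e_i$ for $1\leq i\leq n$. It is triangulated by the $n$ joins $[a_1,\dots,a_i]*[b_i,\dots,b_n]$. We choose a primitive triangulation of $[b_1,\dots,b_n]$, and subdivide each join by the join of the triangulations of its two factors. The direction lattices of these factors, together with $b_i-a_i=e_i-e_0$, generate the direction lattice of $\Delta_{d+1}$. Hence the new simplices are primitive.
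\end{proof}

Finally, we will use the combinatorial form of the semistable reduction theorem, due to F.~Knudsen, D.~Mumford and A.~Waterman.

\begin{prop}[{\cite[Chapter~III]{KKMS}}]\label{prop:kkms}
Let $\Pi$ be a polyhedral subdivision, with rational vertices, of an integral polytope $P$. There is an integer $\nu\geq1$ such that $\nu\Pi$ is refined by a primitive triangulation of $\nu P$.
\end{prop}

\section{An Expansion Theorem for Primitive Triangulations}

From now on $n$ is at least $3$.

\begin{defi}[Separation Number]\label{def:sep}
Let $K$ be a triangulation of $\Delta_M$. A \emph{separation} of $K$ is a partition $A\sqcup S\sqcup B$ of its interior vertices such that no edge joins $A$ to $B$. It \emph{halves} a set $W$ of interior vertices if each of $A$ and $B$ contains at most half of $W$. We denote by $\sep(K)$ the least integer $s$ such that every $W$ of even cardinality is halved by a separation with $|S|\leq s$.
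\end{defi}

Our elementary block is a thin box whose triangulation is standard on the boundary but contains many long parallel edges. Let $Q:=[0,3]^{n-1}$ be endowed with the standard triangulation. Its diagonal is a path of three edges with vertices $0$, $a:=\one$, $b:=2\cdot\one$ and $3\cdot\one$. The construction is depicted in Figure~\ref{fig:beam}.

\begin{prop}[Twisted Beam]\label{prop:beam}
Let $\ell\geq1$ and $s$ be integers. There is a primitive triangulation of $Q\times[0,\ell]$ that is standard on the boundary and contains:
\begin{enumerate}
\item The edges $[(0,j),(a,j)]$ and $[(b,j),(3\cdot\one,j)]$, for all integers $j\in[0,\ell]$;
\item The edges $[(a,j),(b,j+s)]$, for all integers $j$ such that $j$ and $j+s$ belong to $[0,\ell]$.
\end{enumerate}
\end{prop}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1]
\draw (0,0) grid (3,3);
\foreach \x in {0,1,2}{\foreach \y in {0,1,2}{\draw (\x,\y)--(\x+1,\y+1);}}
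\draw[very thick] (0,0)--(3,3);
\fill (1,1) circle (.08) node[below right]{$a$};
\fill (2,2) circle (.08) node[below right]{$b$};
\filldraw[fill=white] (1,2) circle (.08);
\filldraw[fill=white] (2,1) circle (.08);
\begin{scope}[xshift=5cm,xscale=1.2,yscale=.6]
\foreach \x in {0,1,2,3}{\draw (\x,0)--(\x,5);}
\foreach \x in {0,2}{
\foreach \y in {0,...,5}{\draw (\x,\y)--(\x+1,\y);}
\foreach \y in {0,...,4}{\draw (\x,\y)--(\x+1,\y+1);}}
\foreach \u/\v in {0/0,0/1,0/3,1/4,2/5,4/5,5/5}{\draw (1,\u)--(2,\v);}
\foreach \u in {0,...,3}{\draw[very thick] (1,\u)--(2,\u+2);}
\node[below] at (1,0) {$a$};
\node[below] at (2,0) {$b$};
\end{scope}
\end{tikzpicture}
\caption{A twisted beam for $n=3$, $\ell=5$ and $s=2$. On the left, the square $Q$ with its late vertices in white. On the right, the triangulation above the diagonal of $Q$.}\label{fig:beam}
\end{figure}

\begin{proof}
The interior lattice points of $Q$ are the vertices of the cube $[1,2]^{n-1}$. We call \emph{late} those that differ from $a$ and $b$. The edge $[a,b]$ passes through the interior of this cube. Hence, if a simplex of $Q$ contains both $a$ and $b$, all its other vertices are late.

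We define a shuffle above every simplex $\sigma$ of $Q$. The steps of the late vertices come after all the other steps, and are in the standard order among themselves. If $\sigma$ does not contain $[a,b]$, the other steps are also in the standard order. If $\sigma$ contains $[a,b]$, we give the date $j$ to $(a,j)$ and the date $j-s$ to $(b,j)$, and we order these steps by date, with priority to $b$ in case of a tie.

These shuffles are compatible with the restriction to faces. The only case to examine is that of a simplex containing $[a,b]$ and a face that does not. Such a face has at most one vertex that is not late, so the dates play no role there. By Lemma~\ref{lem:shuffle}, the triangulations of the prisms $\sigma\times[0,\ell]$ glue into a primitive triangulation of $Q\times[0,\ell]$. It is standard on $Q\times\{0,\ell\}$. It is standard on $\partial Q\times[0,\ell]$, because $a$, $b$ and the late vertices are interior to $Q$. It is also standard above $[0,a]$ and $[b,3\cdot\one]$, which provides the edges of the first kind. Lastly, above $[a,b]$, the steps of date at most $j$ define a function with values $j$ at $a$ and $j+s$ at $b$. Its graph is the desired edge of the second kind.
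\end{proof}

We call $s$ the \emph{twist} of the beam. A beam realises a translation along one line. We therefore need an expander made of such translations.

\begin{prop}[{\cite{GaGa}, see \cite[Theorem~8.2]{HLW}}]\label{prop:gg}
Let $m\geq2$ and consider the four permutations of $(\Z/m)^2$ that send $(x,y)$ to:
\[
(x+2y,\,y),\quad(x+2y+1,\,y),\quad(x,\,y+2x),\quad(x,\,y+2x+1).
\]
The $8$-regular graph that they define has second eigenvalue at most $5\sqrt2$. Equivalently, every real function $f$ with mean zero satisfies $\sum_\gamma\|f\circ\gamma-f\|^2\geq(8-5\sqrt2)\|f\|^2$, where $\gamma$ runs over the four permutations.
\end{prop}

Let $V:=(\Z/m)^n$. Letting these permutations act on the coordinates $(x_i,x_{i+1})$, for all $1\leq i\leq n-1$, we obtain a family $\Gamma$ of $4(n-1)$ permutations of $V$.

\begin{lemm}\label{lem:expander}
Let $V=A\sqcup S\sqcup B$ with $|A|,|B|\leq m^n/2$. If no element of $\Gamma$ sends a point of $A$ to $B$ or a point of $B$ to $A$, then $|S|\geq m^n/(40n)$.
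\end{lemm}

\begin{proof}
Let $E_i$ be the operator that averages a function over $(x_i,x_{i+1})$. The $E_i$ are commuting orthogonal projections, and their product $E$ is the projection on the constants. Thus $1-E\leq\sum_i(1-E_i)$, and Proposition~\ref{prop:gg} yields:
\[
\sum_{\gamma\in\Gamma}\|f\circ\gamma-f\|^2\geq(8-5\sqrt2)\,\|f-Ef\|^2.
\]
We may assume that $|A|\geq(m^n-|S|)/2$. We take for $f$ the characteristic function of $A$. The left hand side counts the pairs $(x,\gamma)$ such that exactly one of $x$ and $\gamma(x)$ lies in $A$. The other one lies in $S$, so there are at most $8(n-1)|S|$ such pairs. Moreover, $\|f-Ef\|^2=|A|(1-|A|/m^n)\geq|A|/2$ and $8-5\sqrt2>4/5$. Therefore $8(n-1)|S|\geq(m^n-|S|)/5$.
\end{proof}

\begin{theo}[Expansion Theorem]\label{thm:expansion}
Let $n\geq 3$ be an integer and $m\geq 2$ be an even integer. There is a primitive triangulation $K$ of the $n$-simplex $\Delta_{24n^2m}$ such that $\sep(K)\geq m^n/(40n)$.
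\end{theo}

\begin{proof}
We set $r:=8(n-1)$, $p:=3r+3$ and $M:=24n^2m$. Since $M\geq n(pm+1)+1$, an integral translate of the simplex $\{M\geq x_1\geq\dots\geq x_n\geq0\}$ contains the cube $[0,pm]^n$ in its interior. We identify $\Delta_M$ with this translate, and we modify its standard triangulation inside the cube. The elements of $\Z/m$ are represented by $0,\dots,m-1$.

\emph{The beams.} Every $\gamma\in\Gamma$ changes only one coordinate $x_i$. It adds to it, modulo $m$, a number $s_\gamma(y)\in\{0,\dots,m-1\}$ that only depends on the list $y$ of the other coordinates. On representatives, it adds either $s_\gamma(y)$ or $s_\gamma(y)-m$. We number the $r$ pairs $(\gamma,\eta)\in\Gamma\times\{0,1\}$ by $\alpha\in\{0,\dots,r-1\}$, and denote by $i(\alpha)$ the index of the coordinate changed by $\gamma$. For every $y\in\{0,\dots,m-1\}^{n-1}$, let $T_{\alpha,y}$ be the box of the points whose coordinate of index $i(\alpha)$ lies in $[0,pm]$ and whose list of other coordinates lies in:
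\[
py+3\alpha\cdot\one+Q.
\]
An interior point of $T_{\alpha,y}$ has $n-1$ coordinates whose residues modulo $p$ belong to the open interval $(3\alpha,3\alpha+3)$. Since $2(n-1)>n$, this cannot happen for two different values of $\alpha$. For a fixed $\alpha$ the boxes are disjoint. Hence all the boxes have disjoint interiors. We replace the standard triangulation of each $T_{\alpha,y}$ by a beam of twist $p\,(s_\gamma(y)-\eta m)$. As beams are standard on their boundaries, the result is a primitive triangulation $K$ of $\Delta_M$.

\emph{The clusters.} For $x\in V$, let $C_x$ be the set made of:
\begin{enumerate}
\item The lattice points of $px+[0,3r]^n$ with at most one coordinate outside $3\Z$;
\item The points $a_{\alpha,x}:=px+(3\alpha+1)(\one-e_{i(\alpha)})$ and $b_{\alpha,x}:=px+(3\alpha+2)(\one-e_{i(\alpha)})$, for all $\alpha$.
\end{enumerate}
These are disjoint sets of interior vertices of $K$, and each of them spans a connected graph. Indeed, the lines of the grid $3\Z^n$ avoid the interiors of the beams, for an interior point of a beam has at least two coordinates outside $3\Z$. The unit segments of these lines are thus edges of $K$, and they connect the points of the first kind. By the first item of Proposition~\ref{prop:beam}, $a_{\alpha,x}$ is adjacent to $px+3\alpha(\one-e_{i(\alpha)})$ and $b_{\alpha,x}$ is adjacent to $px+(3\alpha+3)(\one-e_{i(\alpha)})$. Both are points of the first kind.

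Let $x\in V$ and $\gamma\in\Gamma$. For one value of $\eta$, the representatives of $\gamma(x)$ and $x$ differ by $(s_\gamma(y)-\eta m)e_i$. If $\alpha$ is the number of $(\gamma,\eta)$, the second item of Proposition~\ref{prop:beam} shows that $a_{\alpha,x}$ is adjacent to $b_{\alpha,\gamma(x)}$. So an edge of $K$ joins $C_x$ to $C_{\gamma(x)}$.

\emph{Conclusion.} The set $W:=\{px\mid x\in V\}$ has even cardinality. Let $A\sqcup S\sqcup B$ be a separation that halves it, and $S'$ be the set of the $x$ such that $C_x$ meets $S$. We have $|S'|\leq|S|$. Every other cluster is contained in $A$ or in $B$. This defines a partition $V=A'\sqcup S'\sqcup B'$. It satisfies the hypotheses of Lemma~\ref{lem:expander}, because $px\in C_x$ and no edge joins $A$ to $B$. Hence $|S|\geq m^n/(40n)$.
\end{proof}

\section{Application to Patchworking: the Algebraic Degree of T-Hypersurfaces}

We begin by associating a link to a triangulation. Then we cut this link by hyperplanes to prove Theorem~\ref{thm:gap}. The last paragraph contains the converse estimate in dimension $3$.

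\subsection{The Incidence Link}

A point $z$ of a simplicial complex has a barycentric coordinate $z_u$ for every vertex $u$. It vanishes unless $u$ is a vertex of the smallest simplex containing $z$.

\begin{defi}[Incidence Link]
For every triangle $t=[u,v,w]$ and every edge $e=[u,v]$ of a simplicial complex, we set:
\[
\lambda_t:=\big\{z\in t\;\big|\;\min(z_u,z_v,z_w)=\tfrac1{10}\big\}
\quad\text{and}\quad
\mu_e:=\big\{z\;\big|\;z_u=z_v=\tfrac25\big\}.
\]
The \emph{incidence link} $L(K)$ of a triangulation $K$ of $\Delta_M$ is the union of the sets $\lambda_t$ and $\mu_e$ over the interior triangles and the interior edges of $K$.
\end{defi}

All these sets are pairwise disjoint. Indeed, $\lambda_t$ lies in the relative interior of $t$, and the two largest coordinates of a point of $\mu_e$ determine $e$. A point of $\mu_e$ that lies in a triangle has coordinates $(2/5,2/5,1/5)$, so it belongs to no $\lambda_t$. Each $\lambda_t$ is a circle. If $e$ is interior, $\mu_e$ is a homothetic copy of the simplicial link of $e$, hence an $(n-2)$-sphere. The set $L(K)$ avoids $\partial\Delta_M$.

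\begin{lemm}\label{lem:linked}
Let $\Delta_M$ be affinely embedded in some $\Delta_d\subset\RP^n$. If $e$ is an interior edge of $K$ and $t$ is a triangle containing it, then the class of $\lambda_t$ in $H_1(\RP^n\setminus\mu_e;\Z/2)$ is not zero.
\end{lemm}

\begin{proof}
Write $e=[u,v]$. The set $\delta:=\{z_u=z_v\geq2/5\}$ is the cone over $\mu_e$ whose apex is the middle of $e$. It is an $(n-1)$-ball bounded by $\mu_e$. The intersection with $\delta$ thus defines a linear form on $H_1(\RP^n\setminus\mu_e;\Z/2)$. The circle $\lambda_t$ meets $\delta$ only at the point with coordinates $(9/20,9/20,1/10)$. Near this point $\delta$ is the zero set of $z_u-z_v$, and $\lambda_t$ runs in the direction $u-v$. So $\lambda_t$ crosses $\delta$ once, transversally.
\end{proof}

The point of the next lemma is that the dilation factor does not depend on the triangulation.

\begin{lemm}\label{lem:refine}
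There is an integer $\nu_n$, depending only on $n$, with the following property. For every primitive triangulation $K$ of $\Delta_M$, the set $\nu_nL(K)$ is a full sub-complex of a primitive triangulation of $\Delta_{\nu_nM}$.
\end{lemm}

\begin{proof}
Let $\Sigma$ be a primitive simplex whose vertices are indexed by $(\Z/2)^{n+1}$. Let $\Lambda\subset\Sigma$ be the union of the $\lambda_t$ and $\mu_e$ over all the triangles and edges of $\Sigma$. We cut $\Sigma$ by the hyperplanes $z_u=1/10$ and $z_u=2/5$, and take the barycentric subdivision of the result. We get a rational triangulation in which $\Lambda$ is a full sub-complex. By Proposition~\ref{prop:kkms}, it has a refinement $\Sigma'$ that becomes primitive after dilation by some integer $\nu_n$. The sub-complex $\Lambda$ is still full in $\Sigma'$.

The two ends of an edge of $K$ are distinct modulo $2$, since its middle is not a lattice point. Hence the reduction modulo $2$ defines a simplicial map $\pi\colon K\to\Sigma$ that identifies every simplex of $K$ with a face of $\Sigma$. These identifications respect the lattices, as $K$ is primitive, and the barycentric coordinates. We pull $\Sigma'$ back by $\pi$, simplex by simplex. We obtain a subdivision of $K$ that becomes primitive after dilation by $\nu_n$, and in which $\pi^{-1}(\Lambda)$ is full. Finally, $L(K)$ is a union of connected components of $\pi^{-1}(\Lambda)$, so it is full too.
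\end{proof}

\subsection{A Lower Bound on the Algebraic Degree}

By a theorem of J.~Milnor~\cite{Mil}, the zero set in $\R^k$ of a polynomial of degree at most $D$ has at most $D(2D-1)^{k-1}$ connected components. A hyperplane of $\RP^n$ is covered by $n$ affine charts. Its intersection with the zero set of a form of degree $D$ has therefore at most $n(2D)^{n-1}$ components.

\begin{prop}\label{prop:cut}
Let $K$ be a triangulation of $\Delta_M$, and let $\Delta_M$ be affinely embedded in some $\Delta_d\subset\RP^n$. If $U$ is a regular neighbourhood of $L(K)$ contained in the interior of $\Delta_d$, then:
\[
\sep(K)\leq6n\,(2\adeg\partial U)^{n-1}.
\]
\end{prop}

\begin{proof}
Let $\Phi$ be a homeomorphism of $\RP^n$ that maps $\partial U$ onto a union of components of the zero set $Z$ of a form of degree $D$. Let $W$ be a set of interior vertices of even cardinality. For each $v\in W$ we choose an edge $e(v)$ containing $v$ and a point $q_v\in\Phi(\mu_{e(v)})$, in such a way that these points are distinct. Let $H_0$ be a hyperplane that avoids them. In the affine space $\RP^n\setminus H_0$, we choose a hyperplane $H_1$ that leaves exactly half of them on each side. The complement of $H_0\cup H_1$ is made of two open half-spaces $\Omega_A$ and $\Omega_B$.

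Every interior edge or triangle $\tau$ of $K$ corresponds to one component of $L(K)$, and thus to one component $U_\tau$ of $U$. We say that $\tau$ is \emph{cut} if $\Phi(U_\tau)$ meets $H_0\cup H_1$. A hyperplane contains a non-contractible loop of $\RP^n$, so it is not contained in the ball $\Phi(\Delta_d)$. It is also connected. Hence, if it meets $\Phi(U_\tau)$, it meets $\Phi(\partial U_\tau)$. The sets $\Phi(\partial U_\tau)$ are disjoint unions of components of $Z$, and they do not meet each other. The number of cut simplices is therefore at most the number of components of $Z\cap H_0$ plus that of $Z\cap H_1$, which is at most $2n(2D)^{n-1}$. Let $S$ be the set of the interior vertices that belong to a cut simplex. We have $|S|\leq6n(2D)^{n-1}$.

If $\tau$ is not cut, $\Phi(U_\tau)$ lies in one of the two half-spaces, which we call the \emph{side} of $\tau$. Let $e\subset t$ be an interior edge and a triangle, neither of which is cut. They have the same side. Otherwise $\Phi(\lambda_t)$ would be contractible in a half-space disjoint from $\Phi(\mu_e)$, against Lemma~\ref{lem:linked}.

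Let $v\notin S$ be an interior vertex. The edges and triangles containing $v$ are interior and are not cut. They correspond to the vertices and edges of the simplicial link of $v$, which is connected. Hence they all have the same side. We put $v$ in $A$ or in $B$ according to whether this side is $\Omega_A$ or $\Omega_B$. No edge joins $A$ to $B$, for it would have both sides. If $v\in W\cap A$ then $q_v\in\Omega_A$, and likewise for $B$. So $A\sqcup S\sqcup B$ is a separation that halves $W$.
\end{proof}

\begin{theo}\label{thm:gap}
For every $n\geq 3$ there is a constant $c>0$ with the following property. In every large enough degree $d$, there is a primitive T-hypersurface $X\subset\RP^n$ of degree $d$ such that:
\[
\adeg X\geq c\,d^{\,n/(n-1)}.
\]
\end{theo}

\begin{proof}
Assume that $d\geq48n^2\nu_n$, and let $m$ be the largest even integer such that $24n^2\nu_nm\leq d$. We have $m\geq d/(48n^2\nu_n)$. Let $K$ be the triangulation given by Theorem~\ref{thm:expansion}. We apply Lemma~\ref{lem:refine}, and then Lemma~\ref{lem:extend} as many times as necessary. We obtain a primitive triangulation of $\Delta_d$ that contains a homothetic copy of $L(K)$ as a sub-complex. This copy is full, since the simplices added by Lemma~\ref{lem:extend} do not meet it. By Lemma~\ref{lem:signs}, it has a regular neighbourhood $U$, interior to $\Delta_d$, whose boundary is a union of components of a primitive T-hypersurface $X$ of degree $d$. Proposition~\ref{prop:cut} gives:
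\begin{equation}\label{eq:gap}\tag{G}
\adeg X\geq\adeg\partial U\geq\frac12\left(\frac{m^n}{240\,n^2}\right)^{\frac1{n-1}}\geq c\,d^{\,n/(n-1)}.
\end{equation}
\end{proof}

\begin{coro}
Viro's theorem is false without the convexity hypothesis in every dimension $n\geq 3$ and in every large enough degree, even for primitive triangulations. It remains false if one allows the degree of the algebraic hypersurface to be multiplied by a constant.
\end{coro}

\begin{proof}
An ambient isotopy provides a homeomorphism of $\RP^n$, and $c\,d^{\,n/(n-1)}/d$ tends to infinity with $d$.
\end{proof}

\subsection{An Upper Bound for Links in Dimension Three}

A \emph{polygonal link} of $\RP^3$ is a non-empty disjoint union of simple closed polygons. Each polygon has at least three edges, and the edges are segments of projective lines. The square root in Theorem~\ref{thm:links} comes from the following result of R.~Hartshorne and A.~Hirschowitz.

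\begin{prop}[\cite{HH}]\label{prop:hh}
Let $Y$ be the union of $N$ general lines of $\mathbb{P}^3$, and $k\geq0$ be an integer. The restriction map $H^0(\mathcal{O}_{\mathbb{P}^3}(k))\to H^0(\mathcal{O}_Y(k))$ has maximal rank.
\end{prop}

\begin{lemm}\label{lem:lines}
Let $Y$ be the union of at most $N$ general real lines of $\mathbb{P}^3$, and $k\geq\sqrt{6N}$ be an integer.
\begin{enumerate}
\item A real form of degree $2k+2$ can be prescribed arbitrarily on each line of $Y$;
\item There is a non-negative form $S$ of degree $2k+2$ whose real zero set is the real part of $Y$, and whose Hessian along this set is positive definite in the normal directions.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $I$ be the ideal sheaf of $Y$. Since $N(k+1)\leq\binom{k+3}{3}$, Proposition~\ref{prop:hh} shows that $H^1(I(k))$ vanishes. So do $H^2(I(k-1))\cong H^1(\mathcal{O}_Y(k-1))$ and $H^3(I(k-2))\cong H^3(\mathcal{O}_{\mathbb{P}^3}(k-2))$. Thus $I$ is $(k+1)$-regular. By~\cite[Lecture~14]{Mum}, $H^1(I(2k+2))$ vanishes, which is the first claim, and $I(k+1)$ is generated by its global sections. We take for $S$ the sum of the squares of a real basis of $H^0(I(k+1))$.
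\end{proof}

\begin{theo}\label{thm:links}
Let $L$ be a polygonal link of $\RP^3$ with $N$ edges. There is a non-singular real algebraic surface of degree at most $15\sqrt{N}$ whose real locus is isotopic to the boundary of a tubular neighbourhood of $L$.
\end{theo}

\begin{proof}
We subdivide at most one edge of each component so that all components have an even number of edges. We colour the edges alternately by $1$ and $2$. Let $Y_i$ be the union of the lines spanned by the edges of colour $i$. There are at most $N$ such lines, and they are spanned by disjoint pairs of vertices. A small generic perturbation of the vertices preserves the isotopy class of $L$. After it, each $Y_i$ is a union of general lines, and two lines meet only when their edges share a vertex.

Let $k:=\lceil\sqrt{6N}\rceil$, and let $S_i$ be the form associated to $Y_i$ by Lemma~\ref{lem:lines}. The same lemma provides a form $\psi_i$ of degree $2k+2$ that, on each real line of $Y_i$, is positive inside the edge, negative outside it, and has simple zeros at its ends. We set:
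\[
\psi:=\psi_1S_2+\psi_2S_1+\epsilon\,(x_0^2+\dots+x_3^2)^{2k+2}
\quad\text{and}\quad
F:=S_1S_2-\delta\psi.
\]
Both forms have degree $4k+4$. On a line of $Y_1$, the form $\psi_1S_2+\psi_2S_1$ equals $\psi_1S_2$. It has the sign of $\psi_1$, and zeros of order $3$ at the ends of the edge. The situation is symmetric for $Y_2$. We can therefore fix a small $\epsilon>0$ such that, on each line, $\{\psi\geq0\}$ is a segment slightly longer than the edge, whose ends are simple zeros of $\psi$. Let $L'$ be the union of these segments. It is the link $L$ with two short whiskers at each vertex. We claim that, for small $\delta>0$, the set $\{F\leq0\}$ is a regular neighbourhood of $L'$, and that $F$ vanishes transversally.

Let us first look at a vertex of $L$, in affine coordinates $z$ centred at it. We denote by $E:=\sum z_j\partial_j$ the radial vector field. Near the origin, $S_i$ is a positive definite quadratic form, with smooth coefficients, in two linear equations of the line of colour $i$. Hence $E(S_i)=(2+O(|z|))S_i$. Since $\psi(0)>0$, we also have $E(\psi)=O(|z|)\psi$. So there is a closed ball $B$ around the vertex, independent of $\delta$, on which $\psi$ is positive and:
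\[
E\left(\frac{S_1S_2}{\psi}\right)\geq3\,\frac{S_1S_2}{\psi}.
\]
It follows that $B\cap\{F\leq0\}$ is a star-shaped neighbourhood of the vertex, and that $F$ vanishes transversally along the rays.

Let us now look outside the interiors of these balls. When $\delta$ tends to $0$, the set $\{F\leq0\}$ concentrates along the lines. There, $S_1S_2$ vanishes with a non-degenerate normal Hessian. By the Morse--Bott lemma, it can be locally written as $u^2+v^2$, where $s$ is a coordinate along the line and $(u,v)$ are normal coordinates. After dividing $u$ and $v$ by $\sqrt\delta$, the inequality $F\leq0$ becomes:
\[
u^2+v^2\leq\psi(s,0,0)+O(\sqrt\delta),
\]
where the error is small in the $C^1$ topology on bounded sets. As the zeros of $\psi(s,0,0)$ are simple, this is a thin tube around $L'$, closed by a cap at the free end of each whisker, and $F$ vanishes transversally on its boundary. In particular, $\{F\leq0\}$ meets each sphere $\partial B$ in four small discs around the points of $L'$. Being star-shaped inside $B$, it is radially isotopic there to the usual neighbourhood of the four radii. This proves the claim.

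Since $L'$ collapses to $L$, the surface $\{F=0\}$ is isotopic to the boundary of a tubular neighbourhood of $L$. A small perturbation of $F$ removes its complex singularities and preserves this isotopy class. Lastly, $4k+4\leq4\sqrt{6N}+8\leq15\sqrt N$ because $N\geq3$.
\end{proof}

To apply this theorem to a T-surface we need short cores for its solid tori. They are provided by a theorem of M.~Lackenby.

\begin{prop}[\cite{Lac}]\label{prop:core}
In every triangulation of a solid torus, there is a simple closed curve of the $2$-skeleton that meets the interior of each triangle in at most $10$ straight arcs, and that becomes a core when a collar is attached to the boundary.
\end{prop}

\begin{coro}
Let $D(d)$ be the least integer such that every link carried by a T-surface of degree $d$ is carried by a non-singular real algebraic surface of degree at most $D(d)$. There are constants $c,C>0$ such that, for all large enough $d$:
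\[
c\,d^{3/2}\leq D(d)\leq C\,d^{3/2}.
\]
The same holds if one only considers primitive T-surfaces.
\end{coro}

\begin{proof}
For $n=3$, the components of the incidence link are circles. The neighbourhood $U$ in the proof of Theorem~\ref{thm:gap} is then a union of disjoint solid tori, so the primitive T-surface $X$ carries $L(K)$. An algebraic surface that carries this link has degree at least $\adeg\partial U$. The lower bound follows from~\eqref{eq:gap}.

Conversely, let $L$ be carried by any T-surface of degree $d$. The triangulation of $\Delta_d$ has at most $d^3$ tetrahedra, so their symmetric copies divide $\RP^3$ into at most $8d^3$ tetrahedra. The T-surface cuts each of them into at most two convex polytopes, which are tetrahedra or triangular prisms. After a barycentric subdivision, the disjoint solid tori that define $L$ are triangulated by $O(d^3)$ straight tetrahedra in total. We apply Proposition~\ref{prop:core} to each of them. We obtain a polygonal link with $O(d^3)$ edges. It is isotopic to $L$, because the solid tori remain disjoint when thin collars are attached to them. Theorem~\ref{thm:links} gives the upper bound.
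\end{proof}

Let us end with what these results leave open. Since our triangulations are primitive, they satisfy the tropical Lefschetz theorem and Poincaré duality, and their tropical Hodge numbers are those of an algebraic hypersurface~\cite{BLR,Che}. These properties are therefore not enough to ensure algebraicity.

The hypothesis $n\geq3$ is essential to our construction: in the plane, beams of different directions would have to cross. We do not decide whether every T-curve is isotopic to an algebraic curve of the same degree. The degrees that we obtain are very large, and we do not know the first degree in which a T-surface is not algebraic. Finally, our upper bound only concerns the links carried by T-surfaces. We do not know whether every T-surface of degree $d$ is, as a whole, isotopic to an algebraic surface of degree $O(d^{3/2})$, nor whether the exponent $n/(n-1)$ is optimal when $n\geq4$.

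\end{document}
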